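# Counting and sampling colourings at the uniqueness threshold on graphs of constant girth

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that there is an absolute constant $g_0$ such that the following holds for every $\Delta$. On graphs of maximum degree $\Delta$ and girth at least $g_0$, the number of proper $q$-colourings has a deterministic FPTAS for every $q\ge\Delta+1$, and the Glauber dynamics has spectral gap $\Omega(1/n)$ for every $q\ge\Delta+2$. We also prove the conjecture that colourings of trees have strong spatial mixing for all $q\ge \Delta+1$.

## 1. Introduction

Uniform proper $q$-colourings of the $\Delta$-regular tree have a unique Gibbs measure exactly when $q\ge\Delta+1$ [BW, Jo]. Bandyopadhyay and Gamarnik [BG] used this to approximate the *logarithm* of the number of colourings, for $q\ge\Delta+1$, on graphs whose girth *tends to infinity*. They asked whether the girth requirement can be removed and whether their method leads to sampling.

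The standing conjectures are that strong spatial mixing and efficient approximate counting hold for $q\ge\Delta+1$, and that the Glauber dynamics mixes rapidly for $q\ge\Delta+2$ [Je]. This chain repeatedly recolours a uniformly random vertex with a uniformly random colour absent from its neighbourhood.

### Previous results

* **Trees.** Chen, Liu, Mani and Moitra [CLMM] proved strong spatial mixing for $q\ge\Delta+3$.
* **Girth large in terms of $\Delta$.** For $q\ge\Delta+3$, [CLMM] proved $O(n\log n)$ mixing, and Chen, Feng, Guo, Zhang and Zou [CFGZZ] gave an FPTAS.
* **Constant girth.** For fixed $\delta>0$, large $\Delta$ and $q\ge(1+\delta)\Delta$, rapid mixing was proved by Jain, Mizgerd and Vigoda [JMV]. Chen and Liu [CL] proved a spectral gap $\Omega(1/n)$ in this range at girth 5.
* **All graphs.** For large $\Delta$, Yang [Y] proved a spectral gap $\Omega(1/n)$ for $q\ge(1+1/e+\delta)\Delta$, and [CFGZZ] gives an FPTAS for $q\ge1.809\Delta$.

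### New results

We reach the conjectured number of colours exactly, for every $\Delta$, with a girth bound that does not depend on $\Delta$.

**Theorem 1.** Consider uniform proper list colourings of a finite tree of maximum degree at most $\Delta$, with lists satisfying $|L_u|\ge\deg(u)+1$. Let $\tau,\tau'$ be proper list colourings of the same set of vertices, not containing $v$, that agree at distance less than $k$ from $v$. Then the laws of the colour of $v$ given $\tau$ and given $\tau'$ have total variation distance at most $50\,(1-\frac1{50\Delta})^k$.

There is an absolute constant $g_0$ for which the next two theorems hold.

**Theorem 2.** Fix $\Delta$ and $q\ge\Delta+1$. There is a deterministic algorithm that, given $\varepsilon\in(0,1)$ and an $n$-vertex graph of maximum degree at most $\Delta$ and girth at least $g_0$, approximates its number of proper $q$-colourings within a factor $1\pm\varepsilon$ in time $(n/\varepsilon)^{O_{\Delta,q}(1)}$. For all sufficiently large $\Delta$, girth $500$ suffices.

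**Theorem 3.** Fix $\Delta$ and $q\ge\Delta+2$. On every $n$-vertex graph of maximum degree at most $\Delta$ and girth at least $g_0$, the Glauber dynamics for $q$-colourings has spectral gap $\Omega_{\Delta,q}(1/n)$, and hence mixing time $O_{\Delta,q}(n^2)$.

Theorem 1 is sharp, because for $q\le\Delta$ a boundary colouring of the regular tree can determine the root [BW]. Theorem 3 is sharp in $q$, because $K_{\Delta+1}$ has finite covers of arbitrarily large girth, and the lifted $(\Delta+1)$-colouring admits no move.

We do not compute $g_0$, and the proof gives a very large value. The conjectures for graphs with short cycles remain open.

### Method

We first find a norm in which the tree recursion contracts by a factor $1-\Omega(1/\Delta)$. This rate is the true order, so worst-case correlations need order $\Delta$ levels to decay. Worst-case decay alone therefore cannot give a girth independent of $\Delta$.

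However, the information carried by a *typical* boundary decays by a factor of order $\Delta^{-1/2}$ per level. We use this to show that one step of the linearised tree recursion is valid in the graph itself, with error $O(\Delta^{-2})$. The contraction absorbs this error. The error term involves instances with shorter lists, and a potential function controls how short they can become. The outcome is one stability statement, Proposition 7, which yields both Theorems 2 and 3.

Several ideas come from earlier work. Amortised contraction in a weighted $\ell^2$ norm, and the argument of Section 5.1, follow [CLMM]. Counting by linear programming is due to Moitra [M]; see also [CFGZZ]. Non-reconstruction was used for counting in [E], and approximate fixed points of belief propagation at constant girth in [EHSVY]. Degree reduction by the local lemma appears in [CF].

## 2. Contraction on trees

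A *message* is a probability vector on $[q]$ with all entries at most $1/2$. Given messages $p_1,\dots,p_d$ and a list $L\subseteq[q]$ with $|L|\ge d+1$, the tree recursion is
$$y(c)=\mathbf 1_{c\in L}\prod_i(1-p_i(c)),\qquad \mathcal R_L(p_1,\dots,p_d)=y/\|y\|_1 .$$
Since $1-u\ge4^{-u}$ on $[0,1/2]$, Jensen's inequality gives $\|y\|_1\ge|L|/4$. Hence
$$\|\mathcal R_L(\mathbf p)\|_\infty\le\frac4{|L|},\qquad \|\mathcal R_L(\mathbf p)-\mathcal R_L(\mathbf p')\|_1\le\frac8{|L|}\sum_i\|p_i-p_i'\|_1. \tag{1}$$
If $|L|\ge d+2$, the output is a message, because $\sum_{c'\ne c}y(c')\ge|L|-1-d\ge1\ge y(c)$.

Put $\ell(u)=-\log(1-u)$. For a message $p$ and a vector $s$ supported on $\operatorname{supp}p$, define
$$W(p)=2-\sum_c\ell(p(c))\in[2-2\log2,\,1],\qquad \|s\|_p^2=\frac1{W(p)}\sum_{c\in\operatorname{supp} p}\frac{s(c)^2}{\ell(p(c))}.$$
For a function $A$ on $\operatorname{supp}p$, define
$$\partial_pA(c)=\frac{p(c)}{1-p(c)}\big(A(c)-\mathbb E_pA\big),\qquad [A]_p=\|\partial_pA\|_p .$$
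With $\kappa(u)=u/((1-u)^2\ell(u))$, we have
$$[A]_p^2=\frac1{W(p)}\sum_c\kappa(p(c))\,p(c)\,(A(c)-\mathbb E_pA)^2. \tag{2}$$
The expansion
$$\frac1{\kappa(u)}=1-\frac32u+\sum_{j\ge2}\frac{2u^j}{(j-1)j(j+1)}$$
shows that $\kappa$ is increasing and that $1-\frac32u+\frac13u^2\le1/\kappa(u)\le1-u$. Using $\kappa(1/2)=2/\log 2$, and Cauchy–Schwarz with $W(2-W)\le 1$, we get
$$\operatorname{Var}_pA\le[A]_p^2\le5\operatorname{Var}_pA,\qquad \|s\|_1\le\|s\|_p. \tag{3}$$
In particular $[A]_p\le2\operatorname{osc}A$, where $\operatorname{osc}=\max-\min$.

Throughout, $\rho=1-1/(50\Delta)$.

**Lemma 4.** Let $d\le\Delta$, $|L|\ge d+2$ and $p=\mathcal R_L(p_1,\dots,p_d)$. If each $s_i$ is supported on $\operatorname{supp}p_i$, then
$$\Big[\sum_i s_i\Big]_p\le\rho\,\max_i\|s_i\|_{p_i}.$$

*Proof.* Normalise so that the maximum is $1$. Put
$$A=\sum_i s_i,\qquad x(c)=\sum_i\ell(p_i(c)),\qquad w=\sum_iW(p_i)\le\Delta .$$
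For $c\in L$ let $t(c)=e^{1-x(c)}\in(0,e]$, and let $m=\sum_{c\in L}t(c)$. Then $p=t/m$ and $p(c)x(c)\le1/m$. Let $a=\max_cp(c)$ and $T=ma\le e$.

Cauchy–Schwarz gives $A(c)^2\le x(c)\sum_i s_i(c)^2/\ell(p_i(c))$, so $\mathbb E_pA^2\le w/m$. By (2),
$$[A]_p^2\le\frac{w}{mW(p)/\kappa(a)} .$$
It suffices to prove that $mW(p)/\kappa(a)\ge w+1/20$, since $\Delta/(\Delta+1/20)\le\rho^2$.

Let $\gamma(t)=t-1-\log t\ge0$. From $d\le|L|-2$ we get
$$w=2d-\sum_{c\in[q]}x(c)\le\sum_{c\in L}(2-x(c))-4=m-4-\sum_{c\in L}\gamma(t(c)).$$
From $\ell(u)-u\le u^2/(2(1-u))$ and the two bounds on $1/\kappa$ we get
$$\frac{W(p)}{\kappa(a)}\ge1-\frac32a+\frac13a^2-\frac12\sum_cp(c)^2 .$$
Therefore
$$\frac{mW(p)}{\kappa(a)}-w\ \ge\ \frac72-\frac32T+\frac{aT}3+\sum_{c\in L}\Big(\gamma(t(c))-\frac{p(c)(t(c)-1)}2\Big).$$
The first three terms, together with the summand of one colour attaining the maximum $a$, equal
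$$\frac52-\frac T2-\log T+\frac{a(3-T)}6\ \ge\ \frac{3-e}2 .$$
Any other summand is nonnegative if $t(c)\le1$. If $t(c)>1$, then $\gamma(t)\ge(t-1)^2/(2t)$ shows that it is at least $-p(c)^2t(c)/8$. These summands thus total at least $-ea(1-a)/8\ge-e/32$. Finally, $(3-e)/2-e/32>1/20$. ∎

A *message tree of depth $j$* is a rooted tree with no vertex deeper than $j$ and at most $\Delta$ children per vertex. The vertices $z$ at depth $j$ form its *boundary* and carry messages $m_z$. Every other vertex has a list with at least two more colours than it has children. Applying $\mathcal R$ upwards assigns a message to every vertex.

**Corollary 5.** For two choices $(m_z),(m'_z)$ of boundary messages, the root messages satisfy
$$\|p-p'\|_1\le7\rho^j\max_z\|m_z-m'_z\|_1^{1/2}\le10\rho^j .$$

*Proof.* Interpolate the boundary messages linearly, with parameter $\theta\in(0,1)$. At a vertex with message $p$ put $s=\dot p/(1-p)$.

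At a boundary vertex, $s=\partial_p(\dot p/p)$ and $p\ge\min(\theta,1-\theta)|\dot p|$. So (3) gives $\|s\|_p^2\le5\|m_z-m'_z\|_1/\min(\theta,1-\theta)$.

At any other vertex, differentiating the recursion gives $s=\partial_p(-\sum_i s_i)$, with the sum over its children. Apply Lemma 4 at each level, use $\|\dot p\|_1\le\|s\|_p$ at the root, and integrate over $\theta$. The resulting constant is $\sqrt{40}<7$. ∎

*Proof of Theorem 1.* We may assume $k\ge2$. Delete the coloured vertices, remove their colours from their neighbours' lists, and root the component of $v$ at $v$. Every non-root vertex has at least two more colours than children, and the lists at depth at most $k-2$ are the same for $\tau$ and $\tau'$. By Corollary 5, the message of each child of $v$ changes by at most $10\rho^{k-2}$. By (1), the total variation distance at $v$ is at most $40\rho^{k-2}\le50\rho^k$. ∎

## 3. Typical boundaries

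The *tree measure* $\nu$ of a message tree gives each proper colouring $\sigma$ that respects the lists a probability proportional to $\prod_zm_z(\sigma_z)$. It can be sampled from the root down: each vertex is drawn from its message, conditioned to differ from its parent.

Whatever the other colours are, the colours available at a boundary vertex have total weight at least $1/2$. Changing one boundary message at a time therefore gives
$$d_{TV}(\nu,\nu')\le2\sum_z\|m_z-m'_z\|_1. \tag{4}$$
For trees of positive depth, the same bound holds after conditioning on the root colour.

**Lemma 6.** Fix $h\ge1$ and let $\Delta$ be large in terms of $h$. Consider a message tree of depth $h+1$ whose lists all have size at least $\Delta/40$. Let $\tau$ be the random boundary colouring, $M(\tau)$ the law of the root given $\tau$, and $p=\mathbb EM$ the root message.

(a) Given two colours for a vertex, the two conditional laws of its subtree can be coupled with $O_h(\Delta)$ expected disagreements.

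(b) $\mathbb E\|M-p\|_1=O_h(\Delta^{(5-h)/2})$ and $\Pr\big(\|M-p\|_1>\Delta^{4-h/2}\big)\le e^{-\Delta^4}$.

*Proof.* (a) By (1), messages off the boundary have entries at most $160/\Delta$. Couple from the top down. A non-boundary child of a disagreeing vertex disagrees with probability at most $320/\Delta$. So the expected number of disagreements grows by a factor of at most $320$ per level, and at most $\Delta$ at the last level.

(b) Let $b\ge\Delta/40$ be the size of the root's list. By (1), changing one coordinate of $\tau$ changes $M$ by at most $\lambda=O_h(\Delta^{1-h}/b)$ in $\ell^1$.

Reveal the at most $2\Delta^{h+1}$ colours from the top down. By (a), the Doob martingale of a $\lambda$-Lipschitz real function of $\tau$ has increments $O_h(\lambda\Delta)$. By Azuma's inequality, such a function is subgaussian at scale $O_h(\Delta^{(5-h)/2}/b)$.

Applying this to the $b$ coordinates of $M$ bounds the mean. Applying it to $\|M-p\|_1$ bounds the stated probability by $\exp(-\Omega_h(\Delta^5))$. ∎

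## 4. A stability statement

An *instance* $I$ is a graph with lists $L_v\subseteq[q]$ satisfying $|L_v|\ge\deg(v)+1$. Let $Z(I)>0$ be its number of proper list colourings and $\mu^I$ the uniform law on them. A vertex is *slack* if $|L_v|\ge\deg(v)+2$. The following operations produce instances.

* $I-S$ deletes the vertex set $S$.
* $I^\tau$, for a proper list colouring $\tau$ of $S$, deletes $S$ and removes each colour $\tau_u$ from the lists of the neighbours of $u$. For one vertex we write $I^{v=c}$.
* $I\setminus(v,c)$, for slack $v$, removes $c$ from $L_v$.

Fix an instance $I_0$ and a slack vertex $o$. A *subinstance* is an instance obtained from $I_0$ by deleting vertices and colours. Its *changed vertices* are those that were deleted or lost a colour. For a subinstance $I$ and a vertex $v$ of $I$, the *size* $|I,v|$ is the least cardinality of a connected vertex set of $I_0$ containing $o$, $v$ and all changed vertices. It is infinite if there is no such set.

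A *$k$-local solution* is a function $X$ on subinstances such that
$$X(I)=\sum_{c\in L_v}X(I^{v=c})\qquad\text{whenever }|I,v|\le k. \tag{5}$$
The function $Z$ is a $k$-local solution for every $k$.

Let $X>0$ be a $k$-local solution. For a proper list colouring $\tau$ of a set $S$, put $\pi^I_S(\tau)=X(I^\tau)/X(I)$. We use this only when $o$, the changed vertices, $S$ and the neighbours of $S$ all lie in a connected set of at most $k$ vertices. By (5), the $\pi_S^I$ are then consistent probability laws, and we often omit $S$. They have two properties.

* **Gibbs property.** If $S$ contains a set $T$ and all its neighbours, then given the colours on $S\setminus T$, the colouring of $T$ is uniform among proper extensions. Indeed, $I^\tau$ does not depend on $\tau|_T$. In particular, for slack $v$, the marginal $\pi^I_v$ is a message with support $L_v$.
* **Conditioning.** The laws for $I^\tau$ and $I\setminus(v,c)$ are those for $I$ conditioned on $\tau$ and on $\sigma_v\ne c$, respectively.

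Let $\Delta_0$ be a sufficiently large absolute constant, and let $g_0\ge500$ be sufficiently large in terms of $\Delta_0$. An instance of maximum degree at most $\Delta$ is *$\Delta$-admissible* if either

* $\Delta\le\Delta_0$ and its girth is at least $g_0$, or
* $\Delta>\Delta_0$, its girth is at least $500$, and all its lists have size at least $\Delta/5$.

**Proposition 7.** For each $\Delta$ there are $\alpha,\beta,K>0$ with the following property. Let $I_0$ be $\Delta$-admissible, $o$ a slack vertex, and $X>0$ a $k$-local solution. Let $t\ge0$, and let $\Phi$ be a real function on subinstances such that
$$\Big|\Phi(I)-\sum_c\pi^I_v(c)\,\Phi(I^{v=c})\Big|\le t\,e^{\alpha|I,v|}\qquad\text{whenever }|I,v|\le k. \tag{6}$$
Then for every $c\in L_o$,
$$|\Phi(I_0)-\Phi(I_0\setminus(o,c))|\le K\big(t+\|\Phi\|_\infty e^{-\beta k}\big).$$

## 5. Proof of Proposition 7

In this section $K$ denotes constants depending only on $\Delta$, and $O(\cdot)$ hides absolute constants. Empty maxima are $0$. We may assume that $k$ is large in terms of $\Delta$.

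A *state* is a pair $x=(I,v)$ with $v$ slack in $I$ and $|x|:=|I,v|\le k/2$. With $p=\pi^I_v$, set
$$A_x(c)=\Phi(I^{v=c}),\qquad s_x=\partial_pA_x,\qquad\Gamma(x)=\|s_x\|_p=[A_x]_p .$$
In each argument below, $\epsilon$ denotes the largest right-hand side of (6) that the argument uses.

We record three consequences of (6). First, iterating it gives
$$\big|\Phi(I)-\mathbb E_{\tau\sim\pi^I_S}\Phi(I^\tau)\big|\le|S|\epsilon. \tag{7}$$
Second, applying it at $v$ in both $I$ and $I\setminus(v,c)$ gives
$$\big|\Phi(I)-\Phi(I\setminus(v,c))-s_x(c)\big|\le2\epsilon,\qquad\text{where }|s_x(c)|\le\Gamma(x). \tag{8}$$

Third, call a state $(I',u)$ an *$S$-successor* of $I$ if $u$ is adjacent to $S$ and $I'$ arises from $I-S$ by removing at most $|N(z)\cap S|$ colours at each vertex $z$. Let $\Gamma'$ be the maximum of $\Gamma$ over these states. Suppose that colourings $\tau,\tau'$ of $S$ differ at exactly $j$ of the vertices having a neighbour outside $S$. Then
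$$|\Phi(I^\tau)-\Phi(I^{\tau'})|\le2\Delta j\,(\Gamma'+2\epsilon). \tag{9}$$
To see this, start from $I-S$ and remove the colours forbidden by the vertices where $\tau$ and $\tau'$ agree. Each of $I^\tau,I^{\tau'}$ is then reached by at most $\Delta j$ further removals. Each removal is at a slack vertex, so (8) applies.

We will choose weights $\omega(I)\ge1$ with $\omega(I_0)=1$, and bound
$$H=\max_{x=(I,v)}\frac{\Gamma(x)}{\omega(I)e^{\alpha|x|}} .$$
Call $x$ *interior* if $|x|\le k/C$. Here $C=C(\Delta)$ is large enough that all sets and successors used below for $x$ fit within size $k/2$. This is possible because their sizes will be at most $K|x|$. We show that, for some $\delta=\delta(\Delta)>0$, every interior state satisfies
$$\frac{\Gamma(x)}{\omega(I)e^{\alpha|x|}}\le(1-\delta)H+Kt. \tag{10}$$
For any other state the ratio is at most $4\|\Phi\|_\infty e^{-\alpha k/C}$. Hence $H\le Kt/\delta+4\|\Phi\|_\infty e^{-\alpha k/C}$, and (8) at $(I_0,o)$ proves the proposition.

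It remains to prove (10). Fix an interior state $x=(I,v)$.

### 5.1 The case $\Delta\le\Delta_0$

Take $\omega\equiv1$. We choose $r$ and then $h$ large in terms of $\Delta$. We take $g_0>2(r+h)+5$ for all $\Delta\le\Delta_0$.

Let $S$ be the set of vertices at distance $r+1$ from $v$ in $I$, and fix $a,b\in L_v$. Let $\tau$ colour part of $S$, and let $S'$ be the uncoloured part. We claim that
$$\sum_{z\in S'}d_{TV}\big(\pi_z^{I^\tau}(\cdot\mid\sigma_v=a),\ \pi_z^{I^\tau}(\cdot\mid\sigma_v=b)\big)\le5\Delta\rho^r. \tag{11}$$

In $I^\tau$, condition on the colours at distance $r+h+2$ from $v$. The ball of radius $r+1$ then carries a tree measure. By Corollary 5, its boundary messages vary by at most $10\rho^h$ with the conditioning. By (4), we may replace $\pi^{I^\tau}$ in (11) by one fixed tree measure $\nu$, at a cost of at most $40|S|^2\rho^h$. We choose $h$ so that this is at most $\Delta\rho^r$.

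For $\nu$, the sum in (11) equals $\mathbb E[f\mid\sigma_v=a]-\mathbb E[f\mid\sigma_v=b]$, where $f=\sum_zf_z(\sigma_z)$ for suitable indicator functions $f_z$. Tilt each boundary message by $e^{\theta f_z}$. The difference of expectations is the derivative of $\log(y(a)/y(b))$ at $\theta=0$, with $y$ computed at the root. In the notation of the proof of Corollary 5, this derivative is $\sum_i(s_i(b)-s_i(a))$, summed over the children of $v$.

The boundary derivatives have norm $[f_z]_{m_z}\le2$. By Lemma 4, each $s_i$ has norm at most $2\rho^r$. So the sum for $\nu$ is at most $4\Delta\rho^r$, which proves (11).

Let $D_j$ be the maximum of $|\Phi((I^\tau)^{v=a})-\Phi((I^\tau)^{v=b})|$ over all $\tau$ that leave $j$ vertices of $S$ uncoloured. If $j=0$, the component of $v$ has bounded size, and all its colourings lead to the same instance. So (7) gives $D_0\le K\epsilon$.

If $j\ge1$, some $z\in S'$ contributes at most $5\Delta\rho^r/j$ to (11). Expanding both terms at $z$ by (6), and using (9) for the set $\{z\}$, gives
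$$D_j\le D_{j-1}+2\epsilon+\frac{5\Delta\rho^r}j\cdot2\Delta(\Gamma'+2\epsilon).$$
Here $\Gamma'$ is a maximum over states of size at most $|x|+m$, where $m$ bounds the size of a ball of radius $r+2$. Summing over $j$,
$$\Gamma(x)\le2\operatorname{osc}A_x\le20\Delta^2\rho^r\big(1+(r+1)\log\Delta\big)\Gamma'+K\epsilon .$$
Choose $r$ so that the coefficient of $\Gamma'$ is at most $1/2$, and choose $\alpha$ with $e^{\alpha m}\le3/2$. Since $\epsilon\le Kte^{\alpha|x|}$, this gives (10).

### 5.2 The case $\Delta>\Delta_0$, with long lists

For $\Delta>\Delta_0$ put $\eta=\Delta^{-20}$, $\alpha=\Delta^{-23}$ and
$$\Psi(I)=\sum_u\Big(\frac\Delta5-|L_u|\Big)_+,\qquad \chi(I)=\max_u\Big(\frac\Delta{20}-|L_u|\Big)_+,\qquad\omega(I)=2^{\chi(I)}e^{\eta\Psi(I)} .$$
In this subsection we assume that all lists of $I$ have size at least $\Delta/40$.

Let $u_1,\dots,u_d$ be the neighbours of $v$. They are slack in $J=I-v$. Let $T_i$ be the ball of radius $18$ about $u_i$ in $J$. These are disjoint, mutually non-adjacent trees. Let $B$ be their union, and $\partial B$ the set of their vertices at depth $18$. Then $|\partial B|\le\Delta^{19}$.

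**Step 1. There are tree measures $\nu_i$ on $T_i$ such that $\nu=\bigotimes_i\nu_i$ satisfies**
$$d_{TV}(\pi^J_B,\nu)=O(\Delta^{-23}). \tag{12}$$

Let $h=180$ and $N=\Delta^2$. Sample $\sigma$ from $\pi^J$ on the vertices within distance $N+202$ of $v$ in $I$. For a directed edge $\vec e=(z\to z')$ of $J$, consider the tree growing from $z$ away from $z'$. For $j\in\{h,h+1\}$, let $M^j_{\vec e}$ be the root marginal of this tree when its vertices at depth $j+1$ are fixed to their colours in $\sigma$. Then $M^{h+1}_{\vec e}$ is $\mathcal R_{L_z}$ applied to the messages $M^h$ on the other edges directed into $z$.

Condition on all colours except those at depth at most $h+1$ in this tree. By the Gibbs property, the remaining colours follow a tree measure of depth $h+1$, conditioned on $\sigma_z\ne\sigma_{z'}$. That event has probability at least $1/2$. For this tree measure, the quantities $M$ and $p$ of Lemma 6 are $M^h_{\vec e}$ and $M^{h+1}_{\vec e}$. Hence
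$$\|M^h_{\vec e}-M^{h+1}_{\vec e}\|_1\le\Delta^{-86} \tag{13}$$
except with probability $2e^{-\Delta^4}$. By a union bound, with probability at least $1-e^{-\Delta}$, (13) holds for all directed edges within distance $N$ of $\partial B$.

Fix $z\in\partial B$, and let $\vec e$ be the edge to its parent. Form the tree of non-backtracking walks in $J$ of length at most $N$ that start at $z$ and do not begin with $\vec e$. Let $P_j$ be its root message when the nodes at depth $j$ carry the corresponding messages $M^h$. Thus $P_0=M^h_{\vec e}$.

Putting the messages $M^{h+1}$ at depth $j$ instead produces $P_{j+1}$. So when (13) holds, Corollary 5 gives $\|P_j-P_{j+1}\|_1\le7\rho^j\Delta^{-43}$. Let $m_z$ be the root message when the nodes at depth $N$ carry the uniform laws on their lists. This message does not depend on $\sigma$, and
$$\|M^h_{\vec e}-m_z\|_1\le\frac{7\Delta^{-43}}{1-\rho}+10\rho^N=O(\Delta^{-42}).$$

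Given the colours at distance $200$ from $v$, the law on $B$ is the product of the tree measures with boundary messages $M^h_{\vec e}$. Let $\nu_i$ have boundary messages $m_z$. Then (12) follows from (4).

**Step 2. The effects of the neighbours are nearly additive.**

Let $\Gamma'$ be the maximum of $\Gamma$ over the $B$-successors of $J$, and let $\lambda=2\Delta(\Gamma'+2\epsilon)$. For colourings $\tau$ of $B$, the function $F(\tau)=\Phi(J^\tau)$ depends only on $\tau|_{\partial B}$. By (9) it is $\lambda$-Lipschitz, so $\operatorname{osc}F\le\Delta^{19}\lambda$.

Fix $c\in L_v$. For $Q\subseteq[d]$, let $E_Q$ be the event that $\sigma_{u_i}\ne c$ for all $i\in Q$. Let $J_Q$ be $J$ with $c$ removed from the lists of these vertices, so that $J_{[d]}=I^{v=c}$. Put $f(Q)=\mathbb E_\nu[F\mid E_Q]$.

By (1), $\nu(E_Q)\ge(1-160/\Delta)^\Delta$, which is bounded below by a positive absolute constant. So (7) and (12) give
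$$|\Phi(J_Q)-f(Q)|\le O(\Delta^{-4}\lambda)+K\epsilon. \tag{14}$$

Let $\nu_i^c$ be $\nu_i$ conditioned on $\sigma_{u_i}\ne c$. For distinct $i,j\notin Q$, the second difference
$$f(Q\cup\{i,j\})-f(Q\cup\{i\})-f(Q\cup\{j\})+f(Q)$$
is the integral of $F$ against $(\nu_i^c-\nu_i)\otimes(\nu_j^c-\nu_j)$ and a probability measure on the other trees.

Integrate first over $T_i$. By Lemma 6(a), this leaves a function of the other boundary colours that is bounded by $O(\Delta\lambda)$. On the boundary of $T_j$, the density of $\nu_j^c$ with respect to $\nu_j$ is $(1-M(c))/(1-p(c))$, in the notation of Lemma 6. By Lemma 6(b) with $h=17$, the two boundary laws are at distance $O(\Delta^{-6})$. So each second difference is $O(\Delta^{-5}\lambda)$.

Summing at most $\Delta^2$ second differences gives
$$f([d])-f(\emptyset)=\sum_i\big(f(\{i\})-f(\emptyset)\big)+O(\Delta^{-3}\lambda).$$
Put $s_i=s_{(J,u_i)}$, which vanishes outside $L_{u_i}$. Combining the last display with (14) and (8),
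$$\Big|A_x(c)-\Phi(J)+\sum_i s_i(c)\Big|\le O(\Delta^{-2})\Gamma'+K\epsilon\qquad(c\in L_v). \tag{15}$$

**Step 3. Contraction.**

Let $p=\pi^I_v$, $p_i=\pi^J_{u_i}$ and $\tilde p=\mathcal R_{L_v}(p_1,\dots,p_d)$. As $c$ varies, $p(c)$ is proportional to $\pi^J(E_{[d]})$. By (12), $p(c)=(1+O(\Delta^{-22}))\tilde p(c)$.

Replacing $\tilde p$ by $p$ in (2) changes the weights by factors $1+O(\Delta^{-22})$. It changes the mean by $O(\Delta^{-22})\sqrt{\operatorname{Var}_{\tilde p}A}$. By (3), $[A]_p\le(1+O(\Delta^{-22}))[A]_{\tilde p}$ for every $A$. Lemma 4 and (15) now give
$$\Gamma(x)\le\Big(1-\frac1{60\Delta}\Big)\max_i\Gamma(J,u_i)+O(\Delta^{-2})\Gamma'+K\epsilon .$$

We have $\omega(J)\le\omega(I)$. By the girth bound, each vertex of $J-B$ has at most one neighbour in $B$, and at most $\Delta^{20}$ vertices have one. So every $B$-successor has weight at most $2e\,\omega(I)$. All states on the right have size at most $|x|+\Delta^{21}$, and $e^{\alpha\Delta^{21}}=1+O(\Delta^{-2})$. Also $\epsilon\le Kte^{\alpha|x|}$. This proves (10) with $\delta=1/(100\Delta)$.

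### 5.3 The case $\Delta>\Delta_0$, with a short list

Now suppose that some list of $I$ has size less than $\Delta/40$, so that $\chi(I)>\Delta/40$. Start with $S=\{v\}$. While some $u\notin S$ satisfies
$$|L_u|-|N(u)\cap S|<\Delta/20,$$
add it to $S$. Let $s$ be the final size of $S$. Define
$$\Psi_S=\sum_{u\notin S}\Big(\frac\Delta5-|L_u|+|N(u)\cap S|\Big)_+ .$$
Initially $\Psi_S\le\Psi(I)+\Delta$. Adding $u$ removes a term larger than $3\Delta/20$. It raises the other terms by less than $\Delta/20$ in total, because $|L_u|>\deg(u)$ implies that $u$ has fewer than $\Delta/20$ neighbours outside $S$. So at the end
$$0\le\Psi_S\le\Psi(I)+2\Delta-s\Delta/10. \tag{16}$$
Only changed vertices contribute to $\Psi(I)$. Hence $\Psi(I)\le|x|\Delta/5$ and $s\le2|x|+20$.

Each added vertex was either a changed vertex or adjacent to the current $S$. So every $S$-successor has size at most $|x|+2\Delta s$. All its lists have size at least $\Delta/20$, so its weight is at most $e^{\eta\Psi_S}$. Therefore
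$$\Gamma'+\epsilon\le(H+t)\,e^{\eta\Psi_S+\alpha(|x|+2\Delta s)} .$$
By (7) and (9), $\Gamma(x)\le2\operatorname{osc}A_x\le12\Delta s(\Gamma'+\epsilon)$. Using (16) and $\alpha\le\eta/40$,
$$\frac{\Gamma(x)}{\omega(I)e^{\alpha|x|}}\le12e\cdot2^{-\Delta/40}\,\Delta s\,e^{-\eta\Delta s/20}(H+t)\le240\,\Delta^{20}\,2^{-\Delta/40}(H+t)\le\frac{H+t}2 .$$
This proves (10) in the last case, and with it Proposition 7. ∎

## 6. Deterministic counting

*Proof of Theorem 2.* Delete the vertices one at a time. It suffices to approximate each ratio
$$\frac{Z(I)}{Z(I-v)}=\sum_c\frac{Z(I^{v=c})}{Z(I-v)},$$
where $I$ is an induced subgraph with full lists. Each summand is a product of at most $\Delta$ ratios $Z(I_1)/Z(I_0)$. In each of them $I_1=I_0\setminus(o,c)$, the vertex $o$ is slack, and all lists of $I_0$ have size at least $q-1$. In particular $I_0$ is $\Delta$-admissible.

To approximate such a ratio, find by linear programming any $k$-local solution $Y\ge0$ with $Y(I_0)=1$, and output $Y(I_1)$. The program is feasible, since $\tilde Z=Z/Z(I_0)$ is a solution. There are $e^{O_\Delta(k)}$ connected sets of at most $k$ vertices containing $o$. So (5) has $e^{O_{\Delta,q}(k)}$ equations and variables, with integer coefficients bounded by $q$, and it can be solved exactly in time $e^{O_{\Delta,q}(k)}$. Set $Y=0$ on subinstances that occur in no equation.

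Now $X=Y+\tilde Z$ is a positive $k$-local solution. Put $\Phi=Y/X\in[0,1]$. Whenever $|I,v|\le k$,
$$\sum_c\pi^I_v(c)\,\Phi(I^{v=c})=\sum_c\frac{Y(I^{v=c})}{X(I)}=\Phi(I),$$
so (6) holds with $t=0$. Since $\Phi(I_0)=1/2$, Proposition 7 gives $|\Phi(I_1)-1/2|\le Ke^{-\beta k}$. Hence
$$\frac{Y(I_1)}{\tilde Z(I_1)}=\frac{\Phi(I_1)}{1-\Phi(I_1)}=1+O(Ke^{-\beta k}).$$
Taking $k=O_\Delta(\log(2n/\varepsilon))$ makes the total relative error at most $\varepsilon$. ∎

## 7. The Glauber dynamics

In this section constants $K$ may depend on the degree bound and on $q$.

**Corollary 8.** Let $I_0$ be $\Delta$-admissible and $o$ slack. Let $f$ be a function of assignments of colours in $[q]$ that is $1$-Lipschitz for Hamming distance and depends only on vertices at distance at least $R$ from $o$. Then
$$\big|\mathbb E_{\mu^{I_0}}f-\mathbb E_{\mu^{I_0\setminus(o,c)}}f\big|\le Ke^{-\alpha R}.$$

*Proof.* Take $X=Z$ and $\Phi(I)=\mathbb E_{\mu^I}f$, where deleted vertices are assigned colour $1$ when evaluating $f$. The left side of (6) is at most $1$. It vanishes unless $f$ depends on $v$, and in that case $|I,v|\ge R$. So (6) holds for every $k$ with $t=e^{-\alpha R}$. Let $k\to\infty$ in Proposition 7. ∎

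For an instance whose vertices are all slack, the Glauber dynamics is irreducible [Je]. Let $P(I)$ be the least constant such that, under $\mu^I$,
$$\operatorname{Var}f\le P(I)\,\mathcal E(f)\quad\text{for all }f,\qquad\text{where }\ \mathcal E(f)=\sum_u\mathbb E\operatorname{Var}_uf .$$
Here $\operatorname{Var}_u$ is the variance given all colours except that of $u$. The spectral gap equals $1/(nP(I))$. For the empty instance $P=0$.

Call a vertex set *$R$-separated* if its pairwise distances are at least $R$. The next lemma is a two-scale argument of the kind used by Lu and Yau [LY].

**Lemma 9.** Given $D$ and $q$, there are $R$ and $K$ with the following property. Let $I$ have maximum degree at most $D$, girth at least $g_0$, and only slack vertices. If $D>\Delta_0$, assume that all lists have size at least $D/5+1$. Let $\Lambda$ be $R$-separated, and let $P'$ be the maximum of $P(I^\tau)$ over colourings $\tau$ of $\Lambda$. Then $P(I)\le K(1+P')^2$.

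*Proof.* Take $R\ge5$. Let $\pi$ be the law of $\sigma|_\Lambda$. It has full support on $\prod_{z\in\Lambda}L_z$. A subscript $\tau$ denotes conditioning on $\sigma|_\Lambda=\tau$.

For $z\in\Lambda$ let $B_z$ be its closed neighbourhood. For $b\in L_z$, let $n_z(b,\sigma)$ count the colourings of $B_z$ that give $z$ colour $b$ and are compatible with $\sigma$ outside $B_z$. This number lies in $[1,q^D]$ and depends only on the colours at distance two from $z$.

Put $\varphi_{z,b}=n_z(b,\cdot)/n_z(\tau_z,\cdot)$, and let $\tau^{z,b}$ be $\tau$ with $z$ recoloured $b$. For every function $g$ that does not depend on $B_z$,
$$\pi(\tau^{z,b})\,\mathbb E_{\tau^{z,b}}\,g=\pi(\tau)\,\mathbb E_\tau[g\,\varphi_{z,b}]. \tag{17}$$
In particular $\pi(\tau^{z,b})/\pi(\tau)=\mathbb E_\tau\varphi_{z,b}\in[q^{-D},q^D]$.

*The law $\pi$ is weakly dependent.* Let $\tau,\tau'$ differ only at $v$. For any choice of signs, the function $\sum_{z\ne v}\sum_b\pm\varphi_{z,b}$ is $q^{D+1}$-Lipschitz. It depends only on vertices outside $\Lambda$ at distance at least $R-2$ from $v$.

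Both $I^\tau$ and $I^{\tau'}$ arise from a common instance by at most $D$ colour removals at neighbours of $v$. All intermediate instances are $D$-admissible. By Corollary 8, for $R$ large,
$$\sum_{z\ne v}\sum_b|\mathbb E_\tau\varphi_{z,b}-\mathbb E_{\tau'}\varphi_{z,b}|\le\tfrac12 .$$
Under $\pi$, the law of coordinate $z$ given the others is the normalisation of the vector $(\mathbb E_\tau\varphi_{z,b})_b$, whose sum is at least $1$. So the total variation distances between these conditional laws for $\tau$ and $\tau'$ sum to at most $1/2$.

By path coupling, the Glauber dynamics for $\pi$ contracts Hamming distance by a factor $1-1/(2|\Lambda|)$. Its spectral gap is therefore at least $1/(2|\Lambda|)$ [LP, Chapters 13–14]. For any $f$, the function $F(\tau)=\mathbb E_\tau f$ thus satisfies
$$\operatorname{Var}_\pi F\le2\sum_{z,b}\mathbb E_\pi\big(F(\tau^{z,b})-F(\tau)\big)^2. \tag{18}$$

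*The differences of $F$.* Let $r_z=f-\mathbb E[f\mid\sigma\text{ outside }B_z]$. Applying (17) to $g=f-r_z$ gives
$$F(\tau^{z,b})-F(\tau)=\mathbb E_{\tau^{z,b}}r_z-\mathbb E_\tau r_z+\frac{\operatorname{Cov}_\tau(f,\varphi_{z,b})-\operatorname{Cov}_\tau(r_z,\varphi_{z,b})}{\mathbb E_\tau\varphi_{z,b}} .$$
The three terms involving $r_z$ have mean square at most $K\,\mathbb Er_z^2$. Given the colours outside $B_z$, the dynamics on $B_z$ is one of finitely many irreducible chains. So $\mathbb Er_z^2\le K\sum_{u\in B_z}\mathbb E\operatorname{Var}_uf$. These terms therefore contribute at most $K\mathcal E(f)$ to (18).

For fixed $b$, the functions $\varphi_{z,b}$ are bounded and depend on disjoint sets of bounded size. Hence $\operatorname{Var}_\tau(\sum_za_z\varphi_{z,b})\le KP'\sum_za_z^2$ for all real $a_z$. By Cauchy–Schwarz and duality,
$$\sum_z\operatorname{Cov}_\tau(f,\varphi_{z,b})^2\le KP'\operatorname{Var}_\tau f .$$
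Also $\mathbb E_\pi\operatorname{Var}_\tau f\le P'\mathcal E(f)$. Altogether,
$$\operatorname{Var}f=\mathbb E_\pi\operatorname{Var}_\tau f+\operatorname{Var}_\pi F\le K(1+P')^2\mathcal E(f).\qquad∎$$

*Proof of Theorem 3.* We reduce the graph to the empty instance by a bounded number of applications of Lemma 9. Colouring some vertices keeps all remaining vertices slack.

Put $D_1=Q_1=\Delta$. While $D_i>\Delta_0$, set
$$D_{i+1}=\lfloor D_i/2+D_i^{2/3}\rfloor,\qquad Q_{i+1}=Q_i/2-D_i^{2/3}.$$
Each step lowers $Q_i/D_i$ by at most $4D_i^{-1/3}$. Since $D_i$ decreases geometrically and $\Delta_0$ is large, $Q_i\ge3D_i/4$ throughout. Consequently $Q_{i+1}\ge D_i/5+1$.

At stage $i$ we have an instance with degrees at most $D_i$ and lists of size at least $Q_i$. Suppose $D_i>\Delta_0$. For a uniformly random vertex set $A$, Hoeffding's inequality gives
$$\Pr\Big(\big||N(u)\cap A|-\tfrac12\deg(u)\big|>D_i^{2/3}\Big)\le2e^{-2D_i^{1/3}} .$$
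Each of these events depends on at most $D_i^2$ others. By the Lovász local lemma, some $A$ avoids them all.

After colouring any part of $A$ in any way, each remaining vertex $u$ retains at least $|L_u|/2-D_i^{2/3}\ge Q_{i+1}$ colours. After colouring all of $A$, degrees are at most $D_{i+1}$. Partition $A$ greedily into $O_{\Delta,q}(1)$ sets that are $R$-separated, and apply Lemma 9 with $D=D_i$ to each in turn. This bounds $P$ at stage $i$ by a function of $\Delta$, $q$ and the largest value of $P$ at stage $i+1$.

When $D_i\le\Delta_0$, Lemma 9 has no condition on list sizes. We apply it in the same way with $A$ equal to all remaining vertices, and reach the empty instance.

Hence $P=O_{\Delta,q}(1)$, and the spectral gap is $\Omega_{\Delta,q}(1/n)$. The chain has nonnegative spectrum and a uniform stationary law on at most $q^n$ states, so its mixing time is $O_{\Delta,q}(n^2)$ [LP, Chapter 12]. ∎
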